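\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathcal S}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Matsaev's conjecture and dilations on $L^p$-spaces]{Matsaev's conjecture and dilations on $L^p$-spaces:\\ spatial partial isometries\\ and counterexamples for all $p\neq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Matsaev's conjecture for every $p\in(1,\infty)\setminus\{2\}$. The counterexamples are finite matrices whose regular norm is arbitrarily close to one. We also give a negative answer to Peller's weaker, noncommutative version of the conjecture.

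For the same exponents we construct two commuting \emph{positive} contractions that violate the two-variable Matsaev inequality. Hence the dilation theorems of And\^o and Akcoglu--Sucheston have no common generalization. The main tool is a first-order estimate for convolution norms, obtained by cutting isometries into spatial partial isometries and gluing the pieces.

Finally, we exhibit a contraction on $\ell^p$ that has no loose dilation on any superreflexive Banach space.
\end{abstract}

\maketitle

\section{Introduction}

Von Neumann's inequality and the dilation theorems of Sz.-Nagy and And\^o \cite{Ando} reduce many questions about one or two commuting Hilbert space contractions to harmonic analysis. The search for analogues on $L^p$-spaces goes back to the 1960s. For a polynomial $P\in\C[z_1,\dots,z_d]$, let $\|P\|_{[p]}$ be the norm of $P$ evaluated at the coordinate shifts on $\ell^p(\Z^d)$. The \emph{Matsaev inequality} for commuting contractions $T_1,\dots,T_d$ on an $L^p$-space is
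\begin{equation}\label{eq:Matsaev}
\|P(T_1,\dots,T_d)\|\le \|P\|_{[p]},\qquad P\in\C[z_1,\dots,z_d].
\end{equation}
Matsaev conjectured that \eqref{eq:Matsaev} always holds when $d=1$, see \cite{Nikolski}. For positive contractions this follows from the dilation theorem of Akcoglu--Sucheston \cite{AS} and transference \cite{CW}. Coifman--Rochberg--Weiss \cite{CRW} and Peller \cite{Peller} proved it whenever the modulus $|T|$ is a contraction. In 2011 Drury \cite{Drury} found, with the help of a computer, a counterexample for $p=4$. We know of no earlier counterexample for general $p\ne2$. Peller also proposed a weaker inequality, in which the shift acts on sequences with values in the Schatten class $\Sp^p$. Arhancet \cite{Arhancet} verified it for large classes of contractions on noncommutative $L^p$-spaces.

Two further problems belong to this circle. The first is whether two commuting positive contractions on an $L^p$-space have a joint isometric dilation, or at least satisfy \eqref{eq:Matsaev}. Joint dilations have been constructed under extra assumptions, notably for Ritt operators \cite{MR}, \cite{ArL}. Ray \cite{Ray} showed that \eqref{eq:Matsaev} fails for sufficiently many commuting contractions, without a positivity requirement. The second problem is whether every contraction on an $L^p$-space has a \emph{loose dilation} in the sense of Arhancet--Le Merdy \cite{AL}, that is, a dilation up to a constant; see also \cite{FG}. The known obstructions to isometric dilations \cite{Peller} do not exclude loose ones. As far as we know, both problems have remained open.

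One step in our approach uses an estimate from the work of Bardadyn, Kwa\'sniewski and McKee \cite{BKM} on Banach algebras of \'etale groupoids. They disintegrate representations on $L^p$-spaces into inverse semigroups of spatial partial isometries, restrict these to Borel sets, and apply H\"older's inequality to the disjointified pieces. The resulting norm estimate depends only on how the domains and the ranges of the pieces overlap. For dilation theory the point is that isometries must respect disjointness relations that a contraction is free to ignore. To make such relations visible to a scalar inequality, we use polynomials $g$ whose norming vectors have pairwise disjoint translates. Our key estimate (Theorem~\ref{thm:derivative}) says that if such a $g$ has $k$ terms and $\lambda$ is any monomial, then
\[
\|g+\varepsilon\lambda\|_{[p]}\le 1+\varepsilon k^{-1/q}+o(\varepsilon),\qquad 1<p<2,\quad 1/p+1/q=1 .
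\]
These polynomials involve an auxiliary variable of order two, which we absorb into one of the operators afterwards.

The first application (Theorem~\ref{thm:one}) is that \emph{Matsaev's conjecture is false for every $p\in(1,\infty)\setminus\{2\}$}. It fails even for contractions whose modulus has norm arbitrarily close to one, so the hypothesis in \cite{CRW}, \cite{Peller} is optimal. A variation of the argument shows that Peller's inequality fails too, already for contractions on commutative $L^p$-spaces (Theorem~\ref{thm:Peller}).

The second application (Theorem~\ref{thm:two}) is that \emph{the inequality \eqref{eq:Matsaev} fails for a pair of commuting positive contractions}, again for every $p\neq 2$. We also obtain two explicit commuting $6\times 6$ matrices with non-negative entries that are contractive and have no joint dilation.

All the one-variable examples are built from a $2\times2$ contraction that preserves the norms of the basis vectors but destroys their disjointness. Applying it to successive tensor factors makes the obstruction accumulate. This gives our third main result (Theorem~\ref{thm:loose}): \emph{for every $p\ne 2$ there is a contraction on $\ell^p$ with no loose dilation on any superreflexive space}. We do not decide whether the scalar inequality \eqref{eq:Matsaev} holds up to a constant, see Remark~\ref{rem:open}.

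Section~\ref{sec:prelim} collects the facts on spatial isometries and polynomial norms, and explains how to remove the auxiliary variable. The key estimate is proved in Section~\ref{sec:separating} and applied in Section~\ref{sec:counter}. Loose dilations are the subject of Section~\ref{sec:loose}.

\section{Spatial isometries and polynomial norms}\label{sec:prelim}

Throughout, scalars are complex, $1<p<\infty$ and $1/p+1/q=1$. Measures are localizable, which does not restrict the class of $L^p$-spaces, and measurable sets are considered modulo null sets. We use the pairing $\langle\eta,\xi\rangle=\int\eta\xi\,d\mu$. A unit vector $\xi\in L^p(\mu)$ has a unique norming functional $\xi^\sharp=\overline{\xi}|\xi|^{p-2}\in L^q(\mu)$. For a matrix $T$, we write $|T|$ for the matrix of absolute values of its entries.

\subsection{Spatial partial isometries}

Let $p\neq2$. By the Banach--Lamperti theorem \cite{Lamperti}, \cite[Proposition 2.5]{BKM}, every invertible isometry $V$ of $L^p(\mu)$ is \emph{spatial}. This means that $V=\omega\,w^{1/p}T_\Phi$, where $|\omega|=1$, $T_\Phi$ is the composition operator of an automorphism $\Phi$ of the measure algebra, and $w$ is the associated Radon--Nikodym derivative. Consequently
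\begin{equation}\label{eq:spatial}
\supp V\xi=\Phi(\supp\xi),\qquad
\int|V\xi|^{p-1}|V\zeta|\,d\mu=\int|\xi|^{p-1}|\zeta|\,d\mu
\end{equation}
for all $\xi,\zeta\in L^p(\mu)$. For a measurable set $D$, the operator $V1_D$ is a \emph{spatial partial isometry} with domain $D$ and range $\Phi(D)$. The next lemma is the case we need of the H\"older estimate in the proof of \cite[Theorem 5.5]{BKM}.

\begin{lem}\label{lem:Holder}
Let $V_j1_{D_j}$, $j=1,\dots,k$, be spatial partial isometries on $L^p(\mu)$ with ranges $R_j$. For all $\xi\in L^p(\mu)$ and $\eta\in L^q(\mu)$,
\[
\sum_{j}\int|\eta|\,|V_j(1_{D_j}\xi)|\,d\mu\le
\Big\|\sum_j1_{D_j}\Big\|_\infty^{1/p}\,\Big\|\sum_j1_{R_j}\Big\|_\infty^{1/q}\,\|\xi\|_p\|\eta\|_q .
\]
\end{lem}
\begin{proof}
The $j$-th term is at most $\|1_{D_j}\xi\|_p\|1_{R_j}\eta\|_q$. Now apply H\"older's inequality to the sum over $j$.
\end{proof}

Disjointness is detected by Clarkson's inequality. For $1<p<2$ and $a,b\in L^p(\mu)$,
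\begin{equation}\label{eq:Clarkson}
\|a+b\|^p+\|a-b\|^p\le 2\big(\|a\|^p+\|b\|^p\big),
\end{equation}
with equality if and only if $a$ and $b$ have disjoint supports \cite{Lamperti}. The inequality \eqref{eq:Clarkson} also holds in $\Sp^p$, and $\Sp^p$ is uniformly convex \cite{McCarthy}.

\subsection{Polynomials and dilations}

Let $\Gamma$ be a discrete abelian group, written multiplicatively, and let $X$ be a Banach space. For $f\in\C\Gamma$ we denote by $\|f\|_{[p,X]}$ the norm of convolution by $f$ on $\ell^p(\Gamma,X)$, and we put $\|f\|_{[p]}:=\|f\|_{[p,\C]}$. Transposition followed by inversion in $\Gamma$ gives
\begin{equation}\label{eq:duality}
\|f\|_{[p,X]}=\|f\|_{[q,X']}.
\end{equation}
Passing to transposed matrices will therefore reduce all our results to the case $p<2$.

We mostly use the group $\Gamma_d:=\Z_2\times\Z^d$ with generators $s,z_1,\dots,z_d$, where $s^2=1$. A \emph{polynomial on} $\Gamma_d$ is an element $f=f_0+sf_1$ with $f_0,f_1\in\C[z_1,\dots,z_d]$. If $T=(T_1,\dots,T_d)$ are commuting operators and $\sigma$ is an involution commuting with them, we put $f(\sigma,T):=f_0(T)+\sigma f_1(T)$.

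\begin{defn}
A \emph{joint dilation} of commuting operators $T_1,\dots,T_d$ on an $L^p$-space $E$ consists of commuting isometries $U_1,\dots,U_d$ on an $L^p$-space $\widetilde E$ and contractions $J:E\to\widetilde E$, $Q:\widetilde E\to E$ such that
\[
T_1^{n_1}\cdots T_d^{n_d}=QU_1^{n_1}\cdots U_d^{n_d}J,\qquad n_1,\dots,n_d\ge0 .
\]
The isometries need not be invertible or positive.
\end{defn}

\begin{lem}[Transference, cf.\ \cite{CW}]\label{lem:transference}
Suppose that $T_1,\dots,T_d$ have a joint dilation, and let $\sigma$ be the flip on $E\oplus_pE$. Then $\|f(\sigma,T\oplus T)\|\le\|f\|_{[p]}$ for every polynomial $f$ on $\Gamma_d$.
\end{lem}
\begin{proof}
We may assume that the $T_i$ are isometries. Together with $\sigma$, the operators $T_i\oplus T_i$ define a representation $\gamma\mapsto U_\gamma$ of the semigroup $\Z_2\times\Z_+^d$ by isometries. Let $\Lambda_L:=\Z_2\times\{0,\dots,L\}^d$, and choose $D$ with $\supp f\subseteq\Lambda_D$. Given $\xi$, put $\Xi(\gamma):=U_\gamma\xi$ for $\gamma\in\Lambda_{L+D}$, and $\Xi(\gamma):=0$ otherwise. For $\gamma\in\Lambda_L$ we have $U_\gamma f(\sigma,T\oplus T)\xi=\sum_\lambda f(\lambda)\Xi(\gamma\lambda)$. Fubini's theorem gives
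\[
|\Lambda_L|\,\|f(\sigma,T\oplus T)\xi\|^p\le\|f\|_{[p]}^p\,|\Lambda_{L+D}|\,\|\xi\|^p .
\]
Let $L\to\infty$.
\end{proof}

\subsection{Removing the involution}

We now show that a failure of the Matsaev inequality on $\Gamma_d$ produces a failure on $\Z^d$. The argument combines a de Leeuw type approximation \cite{deLeeuw} with the familiar construction of a root of an operator as a weighted cyclic shift.

\begin{prop}\label{prop:remove}
Let $T_1,\dots,T_d$ be commuting contractions on $\ell^p_n$, and let $\sigma$ be a permutation matrix that commutes with them and satisfies $\sigma^2=1$. Suppose that
\[
\|f(\sigma,T)\|>\|f\|_{[p,X]}
\]
for some polynomial $f$ on $\Gamma_d$ and some Banach space $X$. Then there are commuting contractions $R_1,\dots,R_d$ on some $\ell^p_m$ and $P\in\C[z_1,\dots,z_d]$ such that
\[
\|P(R)\|>\|P\|_{[p,X]} .
\]
Moreover, $\||R_i|\|\le\max\{1,\||T_i|\|\}$, and the $R_i$ are positive if the $T_i$ are.
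\end{prop}
\begin{proof}
Let $N\ge1$, and let $M>2N$ be even. On the $\ell^p$-sum of $M$ copies of $\ell^p_n$ define
\[
R_1(\xi_0,\dots,\xi_{M-1}):=(\sigma T_1\xi_{M-1},\sigma\xi_0,\dots,\sigma\xi_{M-2}),
\]
and $R_i:=T_i\oplus\dots\oplus T_i$ for $i\geq2$. These are commuting contractions with the properties in the last sentence of the statement. As $M$ is even, $R_1^M=T_1\oplus\dots\oplus T_1$. Put
\[
A(z_1):=\frac1N\sum_{k=0}^{N-1}z_1^{2k},\qquad
P:=A(z_1)\big(f_0(z_1^M,z_2,\dots,z_d)+z_1f_1(z_1^M,z_2,\dots,z_d)\big).
\]
For any $\zeta$ and $k\le j<M$, the $j$-th coordinate of $R_1^k(\zeta,\dots,\zeta)$ is $\sigma^k\zeta$. Hence the $j$-th coordinate of $P(R)(\xi,\dots,\xi)$ is $f(\sigma,T)\xi$ whenever $2N\le j<M$. Therefore
\begin{equation}\label{eq:lower}
\|P(R)\|\ge(1-2N/M)^{1/p}\,\|f(\sigma,T)\|.
\end{equation}

To estimate $\|P\|_{[p,X]}$, let $S=(S_1,\dots,S_d)$ be the shifts on $Y:=\ell^p(\Z^d,X)$, and put $W:=(S_1^M,S_2,\dots,S_d)$. Let $W$ act diagonally on $Y\oplus_pY$, and let $\tau$ be the flip. Then $(\tau,W)$ is a direct sum of $M$ copies of the regular representation of $\Gamma_d$ with coefficients in $X$. Thus $\|f(\tau,W)\|=\|f\|_{[p,X]}$.

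Define $K:Y\to Y\oplus_pY$ by $K\zeta:=(\zeta,S_1\zeta)$. Then $\|K\zeta\|=2^{1/p}\|\zeta\|$ and $\|KS_1\zeta-\tau K\zeta\|=\|S_1^2\zeta-\zeta\|$. Take a unit vector $\xi\in Y$ and put $\zeta:=A(S_1)\xi$. We have $\|\zeta\|\le1$, $\|S_1^2\zeta-\zeta\|\le2/N$ and
\[
KP(S)\xi=f(\tau,W)K\zeta+f_1(W)\big(KS_1\zeta-\tau K\zeta\big).
\]
It follows that
\begin{equation}\label{eq:upper}
\|P\|_{[p,X]}\le\|f\|_{[p,X]}+2\|f_1\|_{\ell^1}/N .
\end{equation}
Now choose first $N$ and then $M$ large, and compare \eqref{eq:lower} with \eqref{eq:upper}.
\end{proof}

\section{Separating polynomials}\label{sec:separating}

In this section $1<p<2$ and $\Gamma$ is a discrete abelian group. By a \emph{representation} we mean a homomorphism $U$ from $\Gamma$ into the invertible isometries of a space $L^p(\mu)$. We extend it linearly to $\C\Gamma$ and write $\xi_\gamma:=U_\gamma\xi$.

\subsection{Vectors with disjoint translates}

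\begin{prop}\label{prop:gluing}
Let $U$ be a representation, $\xi\in L^p(\mu)$ a unit vector and $F\subseteq\Gamma$ a finite set. If the vectors $\xi_\gamma$, $\gamma\in F$, have pairwise disjoint supports, then
\[
\sum_{\gamma\in F}\int|\xi_\gamma|^{p-1}|\xi_\lambda|\,d\mu\le1\qquad\text{for every }\lambda\in\Gamma.
\]
\end{prop}
\begin{proof}
Put $\Omega_\kappa:=\supp\xi_\kappa$ for $\kappa\in\Gamma$. By \eqref{eq:spatial}, the set automorphism of $U_\gamma$ maps $\Omega_\kappa$ onto $\Omega_{\gamma\kappa}$. For $\gamma\in F$ consider the spatial partial isometry $U_{\lambda\gamma^{-1}}1_{D_\gamma}$ with domain $D_\gamma:=\Omega_\gamma\cap\Omega_\lambda$. Its range is $\Omega_\lambda\cap\Omega_{\lambda^2\gamma^{-1}}$.

The domains are pairwise disjoint by assumption. So are the ranges: for distinct $\gamma,\kappa\in F$, the automorphism of $U_{\lambda^2\gamma^{-1}\kappa^{-1}}$ maps the disjoint sets $\Omega_\kappa$ and $\Omega_\gamma$ onto $\Omega_{\lambda^2\gamma^{-1}}$ and $\Omega_{\lambda^2\kappa^{-1}}$. Thus the pieces glue to a single partial isometry. By \eqref{eq:spatial},
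\[
\int|\xi_\gamma|^{p-1}|\xi_\lambda|\,d\mu
=\int|\xi_\gamma|^{p-1}|1_{D_\gamma}\xi_\lambda|\,d\mu
=\int|\xi_\lambda|^{p-1}\,|U_{\lambda\gamma^{-1}}(1_{D_\gamma}\xi_\lambda)|\,d\mu .
\]
Sum over $\gamma\in F$ and apply Lemma~\ref{lem:Holder} to the unit vectors $\xi_\lambda\in L^p(\mu)$ and $|\xi_\lambda|^{p-1}\in L^q(\mu)$.
\end{proof}

\begin{defn}
Let $g\in\C\Gamma$ be non-zero, with support $F$. We call $g$ \emph{separating} if
\begin{enumerate}
\item $|g(\gamma)|=|F|^{-1/p}$ for all $\gamma\in F$;
\item for every representation $U$ and every vector $\xi$ we have $\|U(g)\xi\|\le\|\xi\|$, and equality forces the vectors $\xi_\gamma$, $\gamma\in F$, to have pairwise disjoint supports.
\end{enumerate}
\end{defn}

A separating element satisfies $\|g\|_{[p]}=1$, and the norm is attained at a point mass.

\begin{ex}\label{ex:two-terms}
The polynomial
\[
h:=2^{-1/p}(1+is)
\]
on $\Gamma_d$ is separating. Indeed, write $\sigma:=U_s$. Since $1-i\sigma=-i\sigma(1+i\sigma)$, the vectors $\xi\pm i\sigma\xi$ have the same norm. So \eqref{eq:Clarkson} gives $\|\xi+i\sigma\xi\|^p\le2\|\xi\|^p$, with equality only if $\xi$ and $\sigma\xi$ are disjoint.
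\end{ex}

\begin{ex}\label{ex:four-terms}
The polynomial
\[
g:=4^{-1/p}\big((1+s)z_1^2+(1-s)z_2^2\big)
\]
on $\Gamma_2$ is separating. To see this, write $\sigma:=U_s$, $a:=(1+\sigma)U_{z_1}^2\xi$ and $b:=(1-\sigma)U_{z_2}^2\xi$. Then $\sigma(a+b)=a-b$. Two applications of \eqref{eq:Clarkson} yield
\[
\|a+b\|^p\le\|a\|^p+\|b\|^p=\|\xi+\sigma\xi\|^p+\|\xi-\sigma\xi\|^p\le4\|\xi\|^p .
\]
Suppose that equality holds throughout. Then $a$ is disjoint from $b$, and $\xi$ is disjoint from $\sigma\xi$. By \eqref{eq:spatial}, $U_{z_j}^2\xi$ is disjoint from $\sigma U_{z_j}^2\xi$ for $j=1,2$. The support of $a$ is therefore the disjoint union of the supports of its two summands, and likewise for $b$. Hence all four translates are pairwise disjoint.
\end{ex}

\subsection{The first-order estimate}

\begin{thm}\label{thm:derivative}
Let $g\in\C\Gamma$ be separating, with support $F$, and let $\lambda\in\Gamma$. Then
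\[
\limsup_{\varepsilon\downarrow0}\frac{\|g+\varepsilon\lambda\|_{[p]}-1}{\varepsilon}\le|F|^{-1/q}.
\]
\end{thm}
\begin{proof}
Denote the upper limit by $L$, and choose $\varepsilon_k\downarrow0$ along which it is attained. Pick unit vectors $\xi_k\in\ell^p(\Gamma)$ and $\eta_k\in\ell^q(\Gamma)$ with
\[
\re\langle\eta_k,(g+\varepsilon_k\lambda)*\xi_k\rangle\ge\|g+\varepsilon_k\lambda\|_{[p]}-\varepsilon_k^2 .
\]
Since $\|g\|_{[p]}=1$, we get
\[
\re\langle\eta_k,g*\xi_k\rangle\to1,\qquad\liminf_k\re\langle\eta_k,\lambda*\xi_k\rangle\ge L .
\]
An ultrapower of $\ell^p(\Gamma)$ along a free ultrafilter is isometrically isomorphic to a space $L^p(\mu)$, see \cite{Heinrich}. The regular representation induces a representation $U$ on it. The sequences $(\xi_k)$ and $(\eta_k)$ define a unit vector $\xi$ and a functional $\eta$ of norm at most one, with
\[
\re\langle\eta,U(g)\xi\rangle=1,\qquad\re\langle\eta,\xi_\lambda\rangle\ge L .
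\]
Thus $\|U(g)\xi\|=1$ and $\eta=(U(g)\xi)^\sharp$. As $g$ is separating, the $\xi_\gamma$, $\gamma\in F$, are pairwise disjoint. Hence
\[
|\eta|=|U(g)\xi|^{p-1}=|F|^{-1/q}\sum_{\gamma\in F}|\xi_\gamma|^{p-1}.
\]
Proposition~\ref{prop:gluing} now gives $L\le\int|\eta||\xi_\lambda|\,d\mu\le|F|^{-1/q}$.
\end{proof}

\section{Counterexamples to the Matsaev inequality}\label{sec:counter}

By Theorem~\ref{thm:derivative} and Proposition~\ref{prop:remove}, it remains to find contractions on which $g+\varepsilon\lambda$ grows faster than it does on isometries.

\subsection{One contraction}

For $1<p<2$, let $\sigma$ be the flip on $\ell^p_2$ and put
\begin{equation}\label{eq:H}
H:=2^{-1/p}(1+i\sigma)=2^{-1/p}\begin{pmatrix}1&i\\ i&1\end{pmatrix}.
\end{equation}
By Example~\ref{ex:two-terms}, $H$ is a contraction on $\ell^p_2$. Both of its columns are unit vectors, so $\|H\|=1$. On the other hand, $\||H|\|=2^{1/q}$.

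\begin{thm}\label{thm:one}
Let $p\in(1,\infty)\setminus\{2\}$ and $\delta>0$. There are a contraction $T$ on some $\ell^p_m$ and a polynomial $P\in\C[z]$ such that
\[
\|P(T)\|>\|P\|_{[p]}\qquad\text{and}\qquad\||T|\|\le1+\delta .
\]
\end{thm}
\begin{proof}
By \eqref{eq:duality} we may assume that $p<2$. Choose $t\le1$ with $1<2^{1/q}t\le1+\delta$. The contraction $tH$ commutes with $\sigma$, and $\||tH|\|\le1+\delta$. Consider the polynomial $f:=h+\varepsilon z_1$ on $\Gamma_1$, with $h$ as in Example~\ref{ex:two-terms}. Then $f(\sigma,tH)=(1+\varepsilon t)H$ has norm $1+\varepsilon t$. By Theorem~\ref{thm:derivative},
\[
\|f\|_{[p]}\le1+\varepsilon2^{-1/q}+o(\varepsilon).
\]
Since $t>2^{-1/q}$, we have $\|f(\sigma,tH)\|>\|f\|_{[p]}$ for small $\varepsilon>0$. Apply Proposition~\ref{prop:remove}.
\end{proof}

Peller's question, in the form studied in \cite{Arhancet}, is whether $\|P(T)\|\le\|P\|_{[p,\Sp^p]}$ for every contraction $T$ on a noncommutative $L^p$-space. If we give up control of $|T|$, then uniform convexity can replace the analysis of supports, and this covers Schatten class coefficients.

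\begin{thm}\label{thm:Peller}
Let $p\in(1,\infty)\setminus\{2\}$. There are a contraction $T$ on some $\ell^p_m$ and a polynomial $P\in\C[z]$ such that $\|P(T)\|>\|P\|_{[p,\Sp^p]}$.
\end{thm}
\begin{proof}
Again assume that $p<2$, and put $f:=h+z_1$. Then $f(\sigma,H)=2H$ has norm $2$. By Proposition~\ref{prop:remove}, it suffices to show that $\|f\|_{[p,\Sp^p]}<2$.

The space $Y:=\ell^p(\Gamma_1,\Sp^p)$ embeds isometrically into a Schatten $p$-class as block diagonal operators. So it is uniformly convex and satisfies \eqref{eq:Clarkson}. Let $C$ and $U$ be the operators of convolution by $h$ and $z_1$ on $Y$. They commute, $U$ is an isometry, and $C$ is a contraction by the computation in Example~\ref{ex:two-terms}. Since $h^2=2^{1-2/p}is$, we have $\|C^2\|=2^{1-2/p}<1$. For every unit vector $\xi\in Y$,
\[
1-2^{1-2/p}\le\|(U^2-C^2)\xi\|=\|(U+C)(U-C)\xi\|\le2\|U\xi-C\xi\| .
\]
Thus $U\xi$ and $C\xi$ lie in the unit ball, at a distance bounded below independently of $\xi$. Uniform convexity gives $\|C+U\|<2$.
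\end{proof}

\begin{rem}
The example in Theorem~\ref{thm:Peller} is explicit. For $p<2$, the operator is the $2M\times2M$ matrix
\[
T(\xi_0,\dots,\xi_{M-1})=(\sigma H\xi_{M-1},\sigma\xi_0,\dots,\sigma\xi_{M-2}),
\]
and the polynomial is
\[
P(z)=\tfrac1N\big(1+z^2+\dots+z^{2N-2}\big)\big(2^{-1/p}(1+iz)+z^M\big).
\]
Here $N$ is large, and $M$ is even and large compared with $N$.
\end{rem}

\subsection{Two commuting positive contractions}

A single positive contraction has a dilation \cite{AS}. For pairs, the dilation and the inequality both fail.

\begin{thm}\label{thm:two}
Let $p\in(1,\infty)\setminus\{2\}$.
\begin{enumerate}
\item There are commuting positive contractions $R_1,R_2$ on some $\ell^p_m$ and a polynomial $P\in\C[z_1,z_2]$ such that $\|P(R_1,R_2)\|>\|P\|_{[p]}$.
\item There are commuting positive contractions $T_1,T_2$ on $\ell^p_6$ that have no joint dilation.
\end{enumerate}
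\end{thm}

We construct the matrices first.

\begin{ex}\label{ex:six}
Let $a\in(0,1)$ be the solution of $a^p+a=1$. Since $2^{-p}+2^{-1}<1$, we have
\[
a>1/2 .
\]
Write $E:=\ell^p_6=\C\oplus_p\ell^p_3\oplus_p\ell^p_2$. Let $x$ be the basis vector of the first summand, and let $b_1,b_2$ be the basis of the last one. In the middle summand take the unit vectors
\[
u:=(a,a^{1/p},0),\qquad v:=(0,a^{1/p},a).
\]
They satisfy $\langle u^\sharp,v\rangle=\langle v^\sharp,u\rangle=a^{1/q}a^{1/p}=a$. Define $T_1$ and $T_2$ to be zero on $\ell^p_2$, and put
\[
T_1x:=u,\qquad T_1\xi:=\langle u^\sharp,\xi\rangle b_1+\xi_3b_2,
\]
\[
T_2x:=v,\qquad T_2\xi:=\xi_1b_1+\langle v^\sharp,\xi\rangle b_2,
\]
for $\xi=(\xi_1,\xi_2,\xi_3)\in\ell^p_3$. Both matrices have non-negative entries. Each maps the first summand into the second and the second into the third. They are contractions, because $|\langle u^\sharp,\xi\rangle|^p\le|\xi_1|^p+|\xi_2|^p$ and $|\langle v^\sharp,\xi\rangle|^p\le|\xi_2|^p+|\xi_3|^p$. Finally,
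\begin{equation}\label{eq:products}
T_1^2x=b_1,\qquad T_2^2x=b_2,\qquad T_1T_2x=T_2T_1x=a(b_1+b_2).
\end{equation}
All products of length two vanish on the other two summands, so $T_1T_2=T_2T_1$.
\end{ex}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Assume first that $p<2$. Let $T=(T_1,T_2)$ be as in Example~\ref{ex:six}, let $\sigma$ be the flip on $E\oplus_pE$, and let $g$ be as in Example~\ref{ex:four-terms}. Consider the unit vectors
\[
\xi:=(x,0)\in E\oplus_pE,\qquad\eta:=4^{-1/q}(b_1+b_2,\;b_1-b_2)\in E'\oplus_qE'.
\]
By \eqref{eq:products}, $g(\sigma,T\oplus T)\xi=4^{-1/p}(b_1+b_2,\,b_1-b_2)$. Hence
\[
\langle\eta,g(\sigma,T\oplus T)\xi\rangle=1,\qquad\langle\eta,(T_1T_2\oplus T_1T_2)\xi\rangle=2a\cdot4^{-1/q}.
\]
For $f:=g+\varepsilon z_1z_2$ this gives
\[
\|f(\sigma,T\oplus T)\|\ge1+2a\cdot4^{-1/q}\varepsilon .
\]
By Theorem~\ref{thm:derivative}, $\|f\|_{[p]}\le1+4^{-1/q}\varepsilon+o(\varepsilon)$. Since $2a>1$, for small $\varepsilon>0$ we obtain
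\begin{equation}\label{eq:violation}
\|f(\sigma,T\oplus T)\|>\|f\|_{[p]} .
\end{equation}
If $p>2$, then \eqref{eq:violation} holds, by \eqref{eq:duality}, for the transposes of the matrices constructed for the exponent $q$. These are again commuting positive contractions. In both cases (1) follows from Proposition~\ref{prop:remove}, and (2) follows from Lemma~\ref{lem:transference}.
\end{proof}

\section{Contractions without loose dilations}\label{sec:loose}

The examples above violate inequalities by a fixed factor. We now show that the obstruction to dilating a single contraction can be made arbitrarily large.

\begin{defn}[cf.\ \cite{AL}]
A \emph{loose dilation} of $T\in B(E)$ on a Banach space $X$ consists of bounded operators $J:E\to X$ and $Q:X\to E$ and an invertible $U\in B(X)$ such that
\[
\sup_{k\in\Z}\|U^k\|<\infty\qquad\text{and}\qquad T^k=QU^kJ\quad\text{for }k\ge0 .
\]
Its \emph{constant} is $\|J\|\|Q\|\sup_{k\in\Z}\|U^k\|^2$.
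\end{defn}

In \cite{AL} the space $X$ is an $L^p$-space. Our result also excludes subspaces and quotients of $L^r$-spaces, commutative or not, for all $1<r<\infty$.

\begin{thm}\label{thm:loose}
Let $p\in(1,\infty)\setminus\{2\}$. There are contractions $B_n$ on $\ell^p_{2^n}$, $n\ge1$, with the following properties.
\begin{enumerate}
\item The contraction $\bigoplus_nB_n$ on $\ell^p$ has no loose dilation on any superreflexive Banach space.
\item There is $c_p>0$ such that every loose dilation of $B_n$ on an $L^p$-space has constant at least $c_p(\log(n+1)-1)$.
\end{enumerate}
\end{thm}

Transposing a loose dilation gives a loose dilation of the transposed operator with the same constant, and duals of superreflexive spaces are superreflexive. So we assume that $p<2$, and put
\[
\theta:=2^{1/2-1/p}<1 .
\]
The matrix $H$ in \eqref{eq:H} is $\theta$ times a unitary matrix. On $\ell^p(\{0,1\}^n)=(\ell^p_2)^{\otimes n}$ define
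\[
B_n(\xi_1\otimes\xi_2\otimes\dots\otimes\xi_n):=\xi_2\otimes\dots\otimes\xi_n\otimes H\xi_1 .
\]
This is a direct sum of copies of $H$ followed by a permutation, so it is a contraction. Up to phases and normalization, it is one stage of the fast Walsh--Hadamard transform. The next lemma shows that any dilation of $B_n$ contains the triangular pattern that James \cite{James} used to characterize superreflexivity.

\begin{lem}\label{lem:triangle}
Suppose that $B_n$ has a loose dilation on $X$ with constant at most $c$. Let $Y:=L^p(\{0,1\}^n,X)$, with the uniform probability measure. There are $x_0,\dots,x_n\in Y$ and $\phi_0,\dots,\phi_n\in Y'$ such that $\|x_j\|\le1$, $\|\phi_k\|\le c$ and
\[
\phi_k(x_j)=1\quad\text{for }j\le k,\qquad|\phi_k(x_j)|\le c\,\theta^{\,j-k}\quad\text{for }j>k .
\]
\end{lem}
\begin{proof}
After rescaling $J$ and $Q$, we may assume that $\|U^kJ\|\le1$ and $\|QU^k\|\le c$ for all $k\in\Z$. For $\omega\in\{0,1\}^n$ and $0\le j\le n$ put
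\[
v_{j,\omega}:=B_n^je_\omega=e_{\omega_{j+1}}\otimes\dots\otimes e_{\omega_n}\otimes He_{\omega_1}\otimes\dots\otimes He_{\omega_j}.
\]
These are unit vectors, because the columns of $H$ are. Define
\[
x_j(\omega):=U^{-j}Jv_{j,\omega},\qquad
\phi_k(x):=2^{-n}\sum_\omega\langle v_{k,\omega}^\sharp,QU^kx(\omega)\rangle .
\]
Then $\|x_j\|\le1$ and $\|\phi_k\|\le c$, and
\[
\phi_k(x_j)=2^{-n}\sum_\omega\langle v_{k,\omega}^\sharp,Av_{j,\omega}\rangle,\qquad\text{where }A:=QU^{k-j}J .
\]
If $j\le k$, then $Av_{j,\omega}=B_n^{k-j}v_{j,\omega}=v_{k,\omega}$, so $\phi_k(x_j)=1$.

Now let $j>k$. We use only that $\|A\|\le c$. Fix all coordinates of $\omega$ except $\omega_{k+1},\dots,\omega_j$, and let $I$ be the resulting set of $N:=2^{j-k}$ points. For independent random signs $\epsilon=(\epsilon_\omega)_{\omega\in I}$,
\[
\sum_{\omega\in I}\langle v_{k,\omega}^\sharp,Av_{j,\omega}\rangle
=\mathbb E\Big\langle\sum_{\omega\in I}\epsilon_\omega v_{k,\omega}^\sharp,\;A\sum_{\omega\in I}\epsilon_\omega v_{j,\omega}\Big\rangle .
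\]
The vectors $v_{k,\omega}$, $\omega\in I$, are pairwise disjoint, so $\|\sum\epsilon_\omega v_{k,\omega}^\sharp\|_q=N^{1/q}$. The vector $\sum\epsilon_\omega v_{j,\omega}$ is a tensor product of unit vectors with $H^{\otimes(j-k)}\epsilon$. Its norm is therefore
\[
\|H^{\otimes(j-k)}\epsilon\|_p\le N^{1/p-1/2}\|H^{\otimes(j-k)}\epsilon\|_2=N^{1/p-1/2}\,\theta^{\,j-k}N^{1/2}=N^{1/2}.
\]
Hence the sum over $I$ has modulus at most $cN^{1/q+1/2}=cN\theta^{\,j-k}$. Averaging over the remaining coordinates gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loose}]
(1) Suppose that $\bigoplus_nB_n$ has a loose dilation on a superreflexive space $X$. By Enflo's theorem \cite{Enflo}, we may renorm $X$ to be uniformly convex. All the $B_n$ then have loose dilations on $X$ with constant at most some fixed $c\geq1$. The spaces $Y$ in Lemma~\ref{lem:triangle} embed isometrically into $L^p([0,1],X)$, which is uniformly convex \cite{Day}. So there is $\delta\in(0,1)$, independent of $n$, such that for $y,y'\in Y$ and $0<r\le1$,
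\begin{equation}\label{eq:convex}
\|y\|,\|y'\|\le r,\quad\|y-y'\|\ge\frac1{2c}
\qquad\Longrightarrow\qquad\Big\|\frac{y+y'}2\Big\|\le(1-\delta)r .
\end{equation}

Choose $m$ with $c\theta^m\le1/2$, and apply Lemma~\ref{lem:triangle} with $n=m2^l$. For a dyadic block $I\subseteq\{1,\dots,2^l\}$, let $y_I$ be the average of the vectors $x_{mj}$, $j\in I$. Suppose that $I$ has left half $I_1$ and right half $I_2$, and put $k:=m\max I_1$. Then $\phi_k(y_{I_1})=1$ and $|\phi_k(y_{I_2})|\le1/2$. Thus $\|y_{I_1}-y_{I_2}\|\ge1/(2c)$.

By \eqref{eq:convex} and induction, $\|y_I\|\le(1-\delta)^i$ whenever $|I|=2^i$. For the whole block $I=\{1,\dots,2^l\}$ we get
\[
1=\phi_n(y_I)\le c(1-\delta)^l,
\]
which is false for large $l$.

(2) Let $c$ be the constant of a loose dilation of $B_n$ on an $L^p$-space. Then $Y$ is an $L^p$-space too. Hence the discrete Hilbert transform, with matrix $(1/(k-j))_{k\ne j}$, is bounded on $\ell^p(\Z,Y)$, with norm at most its norm $C_p$ on $\ell^p(\Z)$. Therefore
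\[
\Big|\sum_{j\ne k}\frac{\phi_k(x_j)}{k-j}\Big|\le C_p\,c\,(n+1).
\]
The terms with $j<k$ add up to
\[
\sum_{i=1}^n\frac{n+1-i}{i}\ge(n+1)\big(\log(n+1)-1\big).
\]
The terms with $j>k$ contribute at most $(n+1)c\,\theta/(1-\theta)$ in modulus. So we may take $c_p:=\big(C_p+\theta/(1-\theta)\big)^{-1}$.
\end{proof}

\begin{rem}\label{rem:open}
A loose dilation on an $L^p$-space implies that $\|P(T)\|\le C\|P\|_{[p]}$ for some $C$ and all scalar polynomials $P$. Theorem~\ref{thm:loose} shows that this route to a Matsaev inequality with a constant is not available for general contractions. It does not disprove that inequality, because the functionals $\phi_k$ are not produced by scalar polynomials in $B_n$. We leave this question open. We also do not know whether commuting pairs of positive contractions satisfy \eqref{eq:Matsaev} up to a constant.
\end{rem}

\end{document}
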